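\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Fluctuations of the empirical Kantorovich distance:\\
the flat torus in three and four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit law of the $1$-Wasserstein distance between the uniform measure on the flat torus and the empirical measure of $n$ independent uniform points, in dimensions three and four. In dimension three the fluctuations have order $n^{-2/3}$ and are not Gaussian. In dimension four they have order $n^{-3/4}\sqrt{\log n}$ and are Gaussian. A coupling argument first shows that long transport rays are rare. We then prove that the response of the Kantorovich potential to one sample point is asymptotically a multiple of the Green function of the Laplacian.
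\end{abstract}

\textbf{A.M.S. subject classification:} 60F05, 60D05, 49Q22, 35B27

\textbf{Keywords:} random matching, Kantorovich distance, limit law, coupling, linear response

\tableofcontents

\section{Introduction}

Let $\mu$ be the uniform measure on $\T^d=\R^d/\mathbb Z^d$ and $\mu_n$ the empirical measure of $n$ independent points with law $\mu$. The Kantorovich distance
\[
W_1=W_1(\mu_n,\mu)=\max_{\Lip(f)\le1}\int f\,d(\mu_n-\mu)
\]
is the least cost of moving $\mu$ onto the sample when cost equals distance. Its size has been studied since Dudley~\cite{Dud} and Ajtai--Koml\'os--Tusn\'ady~\cite{AKT}. For $d\ge3$ it has order $n^{-1/d}$ and obeys a law of large numbers~\cite{DY}. Its limit law is known on the line~\cite{BGM}. In higher dimension the general theory gives $\Var W_1\lesssim n^{-1}$, and the available central limit theorems degenerate when a sample is compared with its own law; see the survey~\cite{survey}.

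Recent progress rests on the linearization proposed in~\cite{CLPS} and first justified in~\cite{AST}:
\begin{itemize}
\item \emph{for the quadratic cost}, the Monge--Amp\`ere equation is replaced by the Poisson equation. Limit laws for $W_2^2$ on the torus are now known from Feng--Mordant~\cite{FM} for $d=2,3,4$ and Feng~\cite{Feng} for $d\ge5$. These are the results closest to ours;
\item \emph{for other powers}, the Poisson equation becomes a nonlinear equation of $p$-Laplace type. This has given the exact mean cost in the plane~\cite{AGGT}, and large-scale regularity and concentration for strictly convex costs~\cite{Koch,GKT}.
\end{itemize}

Here we determine the fluctuations of $W_1$ for $d=3$ and $d=4$. The optimal potential $\psi$ solves
\begin{equation}\label{eq:MK}
-\operatorname{div}(\sigma\nabla\psi)=\mu_n-\mu,\qquad |\nabla\psi|=1,\qquad\sigma\ge0 .
\end{equation}
There is no small gradient to expand in, and the cost is flat along transport rays. A Laplacian nevertheless appears at large scales, with a coefficient produced by the randomness.

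We regard \eqref{eq:MK} as a monotone elliptic equation driven by noise. We adapt the two methods with which Gubinelli, Hofmanov\'a and Rana~\cite{GHR} proved decay of correlations for an equation of this kind in stochastic quantization.
\begin{description}
\item[Coupling approach] One compares two solutions whose noises agree in a ball, an idea which \cite{GHR} trace to Funaki~\cite{Fun}. We apply it to the sample and to a copy that is cyclically shifted inside a cube. This replaces the regularity theory that \eqref{eq:MK} lacks.
\item[Linear response approach] In \cite{GHR} convexity bounds the Malliavin derivative of the solution by the free Green function, and covariances are estimated through that derivative. Our derivative is the change in $\psi$ when one point is moved. We bound its distribution function by that of the Green function, and then identify it asymptotically.
\end{description}
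Together they give the following result.

\begin{theorem}\label{thm:main}
For $d\in\{3,4\}$ there is a constant $\kappa=\kappa_d\in(0,\infty)$ such that, in law,
\begin{align*}
n^{2/3}\,(W_1-\E W_1)&\longrightarrow\frac1{8\pi^2\kappa}\sum_{k\in\mathbb Z^3\setminus\{0\}}\frac{N_k^2-1}{|k|^2}&&\text{if }d=3,\\
\frac{n^{3/4}}{\sqrt{\log n}}\,(W_1-\E W_1)&\longrightarrow\frac{N_0}{8\pi\kappa}&&\text{if }d=4,
\end{align*}
where the $N_k$ are independent standard normal variables. In both cases the variances converge to the variance of the limit.
\end{theorem}

\begin{remark}
The constant $\kappa$ is the effective conductivity of a random network carried by the optimal allocation of Lebesgue measure to a Poisson process (Lemma~\ref{lem:cell}). We have no closed formula for it. The proof also identifies the potential itself to leading order, see \eqref{eq:H}.
\end{remark}

The main obstacle is to show that $\kappa$ is finite. A long transport ray acts as an almost perfect conductor, so such rays must be shown to be rare. Rescale the torus to have volume $n$, and let $\psi$ be the optimal potential in these units.

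\begin{theorem}\label{thm:rays}
Let $d\in\{3,4\}$ and $\eps,A>0$. There is $C$ such that, for all $n$ and all $t\ge1$,
\[
\P\Big(\osc_{B(0,t)}\psi>\eps t\Big)\le Ct^{-A}.
\]
In particular, the length of the ray issued from a given point has moments of all orders, uniformly in $n$.
\end{theorem}

Several tools are borrowed. The level-set iterations are those of De Giorgi and Stampacchia~\cite{Sta}. Passing regularity from large to small scales follows the philosophy of~\cite{AS}. Lemma~\ref{lem:basic} is in the spirit of the stability estimates of Delalande--M\'erigot~\cite{DM}. The conductances are the Hessian of semi-discrete transport~\cite{KMT}, and Lemma~\ref{lem:cell} is a version of the cell problem of stochastic homogenization~\cite{JKO}. Uniqueness of the stationary optimal allocation goes back to Huesmann--Sturm~\cite{HS}; we prove the form we need. We do not treat other dimensions or the distance between two samples.

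\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:coupling} contains the deterministic estimates and the proof of Theorem~\ref{thm:rays}. Section~\ref{sec:response} identifies the response to one point and proves Theorem~\ref{thm:main}. Appendix~\ref{sec:app} contains two auxiliary lemmas and the results quoted from the literature.

\subsection{Notations}
\begin{itemize}
\item Throughout, $d\in\{3,4\}$. We write $a\lesssim b$ for $a\le Cb$ with $C$ independent of $n$ and of the variable scales. Further, $|A|$ is Lebesgue measure and $B_r=B(0,r)$.
\item We set $L=n^{1/d}$ and $\T_L=\R^d/L\mathbb Z^d$. The points $X_1,\dots,X_n$ are independent and uniform in $\T_L$, and $\nu=\sum_i\delta_{X_i}$. Objects on $\T_L$ are identified with their periodic lifts, and simple point measures with their supports. Norms $\|\cdot\|_q$ are taken on $\T_L$.
\item The rescaled cost is
\[
F=n^{1+1/d}W_1=\max_{\Lip(\psi)\le1}\Big(\int\psi\,d\nu-\int\psi\,dx\Big).
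\]
The \emph{potential} of $\nu$ is the maximizer $\psi$ with mean zero.
\item An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-A})$ for every $A$.
\item We put $G=\int_1^\infty(p_t-n^{-1})\,dt$, where $p_t$ is the heat kernel of $\T_L$. This is the Green function smoothed at unit scale. It is even, has mean zero, and $|G(x)|\lesssim(1+|x|)^{2-d}$. By Parseval's identity,
\begin{equation}\label{eq:normG}
\|G\|_2^2\asymp L\quad(d=3),\qquad \|G\|_2^2\sim\frac{\log n}{32\pi^2}\quad(d=4).
\end{equation}
\end{itemize}

\section{The coupling approach}\label{sec:coupling}

Let us describe the idea. Shift the points inside a large cube cyclically by a vector $e$. The law of the sample is unchanged, so by concentration the potential barely moves. Near the centre of the cube, however, the new sample is the old one translated by $e$. Comparing two solutions with the same points in a ball then bounds $\psi(\cdot+e)-\psi$. In this way flatness of $\psi$ passes from one scale to a smaller one.

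\subsection{Preliminaries}

A \emph{solution} is a triple $(\nu,\psi,T)$, where $\nu\subset\R^d$ is locally finite, $\psi$ is $1$-Lipschitz, and $T:\R^d\to\nu$ satisfies
\[
|T^{-1}(y)|=1\quad(y\in\nu),\qquad \psi(Tx)-\psi(x)=|x-Tx|\quad(x\in\R^d).
\]
We call $T^{-1}(y)$ the \emph{cell} with centre $y$, and $[x,Tx]$ a \emph{ray}. We use the following facts.
\begin{itemize}
\item We have $\psi(x)=\max_{y\in\nu}(\psi(y)-|x-y|)$. For a.e.\ $x$ the point $Tx$ is the only maximizer, and $\nabla\psi(x)=(Tx-x)/|Tx-x|$.
\item By Kantorovich duality, $n$ distinct points of $\T_L$ and their potential form a periodic solution. Any optimal plan determines $\nabla\psi$, so the potential is unique.
\item For two solutions $(\nu,\psi,T)$ and $(\nu',\psi',T')$ put
\[
u=\psi-\psi',\qquad g=u\circ T-u\circ T',\qquad \cC_t=\{u\circ T'\le t<u\circ T\}.
\]
Both potentials are $1$-Lipschitz, so
\begin{equation}\label{eq:mono}
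u\circ T'\le u\le u\circ T,\qquad g=\int_\R\one_{\cC_t}\,dt .
\end{equation}
\item Since $\one_{\{u\circ T>t\}}=\one_{\{u\circ T'>t\}}+\one_{\cC_t}$, we have the flux identity
\begin{equation}\label{eq:flux}
\int_{\cC_t}w\circ T=\int_{\{u>t\}}w\,d(\nu-\nu')+\int_{\{u\circ T'>t\}}(w\circ T'-w\circ T)
\end{equation}
for every continuous $w$ of compact support. It also holds on the torus.
\end{itemize}

The next lemma is the substitute for ellipticity.

\begin{lemma}\label{lem:basic}
Consider two solutions, a number $h>0$, and a Lipschitz function $\beta$ with values in $[0,1]$, either compactly supported or defined on the torus.
\begin{enumerate}
\item[(i)] If at most $M$ cells of the two solutions meet $\supp\beta$, then
\[
\int\beta|\nabla u|\lesssim\frac1h\int\beta g+hM+h\int|\nabla\beta| .
\]
\item[(ii)] Let $\beta=\zeta\,\phi(u)$, where $\phi$ vanishes outside $(a,b)$. Suppose that $|\cC_t\cap\supp\zeta|\le k$ for $t\in[a,b]$, and that at most $M$ cells meet $\supp\zeta$ and have centre in $\{u>a\}$. Then
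\[
\int\beta|\nabla u|\lesssim k+\frac{k(b-a)}h+hM+h\int|\nabla\beta| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|v+z|\le|v|+z\cdot v/|v|+|z|^2/(2|v|)$ for $v\neq0$. Apply this in the inequalities $\psi(x+z)\ge\psi(T'x)-|x+z-T'x|$ and $\psi(x-z)\ge\psi(Tx)-|x-z-Tx|$. For a.e.\ $x$ we obtain
\begin{align*}
\psi(x+z)&\ge\psi(x)-g(x)+z\cdot\nabla\psi'(x)-\frac{|z|^2}{2|x-T'x|},\\
\psi(x-z)&\ge\psi(x)-z\cdot\nabla\psi(x)-\frac{|z|^2}{2|x-Tx|}.
\end{align*}
Set $D_z\psi=\psi(\cdot+z)+\psi(\cdot-z)-2\psi$ and $\Lambda=|x-Tx|^{-1}+|x-T'x|^{-1}$. Add the two lines, and do the same with $-z$ in place of $z$. This gives
\begin{equation}\label{eq:point}
|z\cdot\nabla u|\le g+\Lambda|z|^2+D_z\psi .
\end{equation}
Summation by parts gives $\int\beta D_z\psi\le|z|^2\int|\nabla\beta|$. A cell with centre $y$ has unit volume, so the integral of $|x-y|^{-1}$ over it is at most $C$. Letting $z$ run through $h$ times the coordinate vectors proves (i).

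For (ii), let $N=(\cC_a\cup\cC_b)\cap\supp\zeta$, so that $|N|\le2k$. On $N$ use the trivial bound $|z\cdot\nabla u|\le4|z|+D_z\psi$. On $\{\beta>0\}\setminus N$ use \eqref{eq:point}. There $a<u\circ T'\le u\circ T\le b$, so $g$ integrates to at most $k(b-a)$ and $\Lambda$ to at most $CM$.
\end{proof}

We can now bound the response to one point by the Green function.

\begin{proposition}\label{prop:green}
Let $\psi,\psi'$ be the potentials of two sets of $n$ points of $\T_L$ that differ in one point. Then $\|u\|_\infty\lesssim1$ and
\[
|\{|u|>t\}|\lesssim t^{-\frac d{d-2}}\quad(t>0),\qquad
\int_{\{t<u<2t\}}|\nabla u|\lesssim t^{-\frac1{d-2}}\quad(CL^{2-d}\le t\le1).
\]
\end{proposition}

\begin{proof}
First subtract a median from $u$. Put $V(t)=|\{u>t\}|$ and $P(t)=t^{-1}\int_{\{t<u<2t\}}|\nabla u|$. The Sobolev inequality in $W^{1,1}$, applied to $\min((u-t)_+,t)$, gives
\[
V(2t)\lesssim P(t)^{d/(d-1)} .
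\]
By \eqref{eq:flux} with $w=1$ we have $|\cC_t|\le1$. By \eqref{eq:mono}, $\nu'(u>t)\le V(t)$, and hence $\nu(u>t)\le V(t)+1$. Apply Lemma~\ref{lem:basic}(ii) with $\zeta=1$ and with $\phi$ equal to $1$ on $[t,2t]$ and to $0$ outside $(t/2,4t)$. We get
\[
P(t)\lesssim\frac1t+\frac1h+\frac ht\Big(1+P(t/4)^{\frac d{d-1}}+P(t/2)+P(2t)\Big).
\]
Let $q=\frac{d-1}{d-2}$, $\tau=\min(t,1)$ and $S=1+\sup_{t>0}\tau^qP(t)$. Then $S$ is finite, because $P(t)\le2n/t$. With $Y=S\tau^{-q}$, the bracket is at most $CY^{d/(d-1)}$. The choice $h=\tau^{1/2}Y^{-d/(2d-2)}$ yields
\[
P(t)\lesssim\tau^{-1}+S^{d/(2d-2)}\tau^{-q}.
\]
Since $d/(2d-2)<1$, it follows that $S\lesssim1$. Thus $P(t)\lesssim\tau^{-q}$ and $V(t)\lesssim\tau^{-d/(d-2)}$. As $u$ is $2$-Lipschitz and $V(1)\lesssim1$, also $\max u\lesssim1$.

The same bounds hold for $-u$. They give $\|u\|_1\lesssim L^2$, so the mean and the median differ by $O(L^{2-d})$. The stated bounds for the normalization with mean zero follow.
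\end{proof}

\subsection{Proof of Theorem \ref{thm:rays}}

We start with an interior estimate.

\begin{lemma}\label{lem:interior}
Let $r$ be large, $\varrho=r^{1.1}$ and $\delta=r^{0.995}$. Consider two solutions with $\nu=\nu'$ in $B(x_0,\varrho)$. Assume that all their rays are shorter than $r$ and that, for all $x$,
\[
\int_{B(x,r)}\big(|z-Tz|+|z-T'z|\big)\,dz\le r^{d+0.01},\qquad\inf_{B(x,r)}u<t_0 .
\]
Then $u(x_0)\le t_0+9\delta$.
\end{lemma}

\begin{proof}
Take $x_0=0$. For $0\le j\le9$ let $t_j=t_0+j\delta$ and $\varrho_j=(1-j/10)\varrho$. Let $N_j$ be the number of cubes of a grid of mesh $r$ that meet $\{u>t_j\}\cap B_{\varrho_j}$. Then $N_0\lesssim r^{0.4}$.

Fix $j\le8$. Choose a cutoff $w$ equal to $1$ on $B_{\varrho_{j+1}+\varrho/30}$ and to $0$ outside $B_{\varrho_j-\varrho/30}$, with $\Lip(w)\lesssim1/\varrho$. For $t\ge t_j$, \eqref{eq:mono} and \eqref{eq:flux} give
\[
|\cC_t\cap B_{\varrho_{j+1}+\varrho/40}|\lesssim\frac1\varrho\int_{\{u>t_j\}\cap B_{\varrho_j}}|Tx-T'x|\,dx\lesssim k:=\varrho^{-1}r^{d+0.01}N_j .
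\]
Let $\zeta$ equal $1$ within distance $2r$ of the cubes counted by $N_{j+1}$ and $0$ beyond distance $3r$. Let $\phi$ equal $1$ on $[t_j+\delta/4,t_j+3\delta/4]$ and $0$ outside $(t_j,t_{j+1})$. Put $\beta=\zeta\phi(u)$.

Each counted cube contains a point where $u>t_{j+1}$, and within distance $r$ of it there is a point where $u<t_j$. Translate the segment joining them by vectors of length at most $\delta/8$. Along each translate, $u$ crosses the whole interval on which $\phi=1$. Hence $\int\beta|\nabla u|\gtrsim N_{j+1}\delta^d$.

Cells have unit volume and diameter at most $2r$. So both $M$ and $\int|\nabla\beta|$ are at most $CN_{j+1}r^d$, and Lemma~\ref{lem:basic}(ii) gives
\[
N_{j+1}\delta^d\lesssim k+k\delta/h+hN_{j+1}r^d .
\]
Take $h$ to be a small multiple of $(\delta/r)^d$. Then
\[
N_{j+1}\lesssim\frac\delta\varrho\,r^{0.01}\Big(\frac r\delta\Big)^{2d}N_j\le r^{-0.05}N_j .
\]
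Therefore $N_9\lesssim r^{-0.05}$, which forces $N_9=0$.
\end{proof}

Define $\vartheta(r)=r^{-1}\sup_{|x-y|\le r}|\psi(x)-\psi(y)|$. Note that $\vartheta(r')\le2\vartheta(r)$ for $r'\ge r$, and that all rays are shorter than $r$ when $\vartheta(r)<1$.

\begin{proposition}\label{prop:flat}
Let $\gamma=1/500$. For every $\eps>0$, w.o.p.\ $\vartheta(r)\le r^{-\gamma}$ for all $r\ge L^\eps$.
\end{proposition}

\begin{proof}
\emph{Step 1: resampling.} Let $Q$ be a cube of side $\varrho\in[L^\eps,L]$. Condition on the set of indices of the points in $Q$ and on the positions of all other points. W.o.p.\ $Q$ contains at most $2\varrho^d$ points.

Let $s=\varrho^{3/4}/10$. By Proposition~\ref{prop:green}, moving one point changes $\fint_{B(x,s)}\psi$ by at most $Cs^{2-d}$. The sum of the squares of these changes is at most $C\varrho^{3-d/2}\le C\varrho^{3/2}$. By McDiarmid's inequality, this average is w.o.p.\ within $\varrho^{4/5}$ of its conditional mean. It is also within $s$ of $\psi(x)$. A union bound over a unit net of points $x$ shows the following. If $\tilde\nu$ agrees with $\nu$ outside $Q$ and has the same conditional law, then
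\begin{equation}\label{eq:resample}
\|\psi-\tilde\psi\|_\infty\lesssim\varrho^{4/5}\quad\text{w.o.p.}
\end{equation}
For $Q=\T_L$ the conditional mean is zero by translation invariance, so $\|\psi\|_\infty\lesssim L^{4/5}$ w.o.p. This proves the claim for $r\ge L^{0.9}$.

\emph{Step 2: local cost.} By Theorem~\ref{thm:quoted}(a), w.o.p.\ some plan from $dx$ to $\nu$ moves no mass farther than $\log n$. Suppose this holds, that $r\ge\log n$, and that $\vartheta(r)$ is small. Let $\mathcal K=\sup_x\int_{B(x,r)}|z-Tz|\,dz$. Let $\zeta$ be a cutoff between $B(x,r)$ and $B(x,2r)$, and subtract a constant so that $\psi(x)=0$. Then $\Lip(\zeta\psi)\lesssim1$ and
\begin{align*}
\int\zeta(z)|z-Tz|\,dz&=\int\zeta\psi\,(d\nu-dz)+\int\psi(Tz)\big(\zeta(z)-\zeta(Tz)\big)\,dz\\
&\lesssim r^d\log n+\vartheta(r)\mathcal K .
\end{align*}
Hence $\mathcal K\lesssim r^d\log n$.

\emph{Step 3: descent.} Let $L^\eps\le r\le L^{0.9}$ and suppose that w.o.p.\ $\vartheta(r)\lesssim r^{-1/400}$. Fix $x_0$ and a vector $e$ with $|e|\le r$. Let $Q$ be the cube of side $4r^{1.1}$ centred at $x_0$. Let $\tilde\nu$ be obtained by translating the points in $Q$ by $-e$ modulo $Q$. It has the same conditional law as $\nu$. In $B(x_0,r^{1.1})$ it agrees with the translate $\nu-e$, whose potential is $\psi(\cdot+e)$. By \eqref{eq:resample}, w.o.p.
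\[
u:=\psi(\cdot+e)-\tilde\psi=\psi(\cdot+e)-\psi+O(r^{0.88}).
\]
The average of $\psi(\cdot+e)-\psi$ over any ball of radius $r$ is $O(|e|\vartheta(r))$. Together with Step 2, this verifies the assumptions of Lemma~\ref{lem:interior} with $t_0=C|e|\vartheta(r)+Cr^{0.88}$. So w.o.p.
\[
\psi(x_0+e)-\psi(x_0)\lesssim|e|\vartheta(r)+r^{0.995}.
\]
Take a union bound over unit nets of $x_0$ and $e$. For $r'=r^{399/400}$ we get $\vartheta(r')\lesssim\vartheta(r)+r^{-1/400}\lesssim r'^{-1/400}$ w.o.p.

Starting from $L^{0.9}$, finitely many such steps lead below $L^\eps$. The intermediate scales are covered by $\vartheta(r)\le2\vartheta(r')$ for $r'\le r$.
\end{proof}

To remove the restriction $r\ge L^\eps$ we compare tori of different sizes.

\begin{lemma}\label{lem:compare}
Consider two solutions with $\nu=\nu'$ in $B_{3\ell}$, where $\ell\ge1$. Suppose that both potentials oscillate by at most $\theta\ell$ in $B_{5\ell}$, with $\theta<1$. Then
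\[
\fint_{B_{\ell/2}}|\nabla u|\lesssim\Big(\theta\fint_{B_{4\ell}}|Tx-T'x|\,dx\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Rays meeting $B_{4\ell}$ are shorter than $\ell$. Normalize $u(0)=0$ and let $w$ be a cutoff between $B_{2\ell}$ and $B_{3\ell}$. From $\int wu\,d(\nu-\nu')=0$ we get
\[
\int_{B_\ell}g\le\int(w\circ T)\,g=\int(w\circ T'-w\circ T)\,u\circ T'\lesssim\theta\int_{B_{4\ell}}|Tx-T'x|\,dx .
\]
Apply Lemma~\ref{lem:basic}(i) with a cutoff between $B_{\ell/2}$ and $B_\ell$ and with $M\lesssim\ell^d$, and optimize in $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rays}]
We may take $t$ large. Let $\Phi:\R_+\to[0,1]$ be Lipschitz, equal to $0$ on $[0,\eps/2]$ and to $1$ on $[\eps,\infty)$. Put $f(n)=\E\,\Phi(t^{-1}\osc_{B_t}\psi)$, and fix a large number $A'$.

Let first $n\le t^{A'}$. If $L\le\eps t/2$, then $f(n)=0$. Otherwise Proposition~\ref{prop:flat} gives $f(n)\lesssim t^{-A}$.

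Now let $t^{A'}/2\le n\le n'\le n^2$ and $\ell=n^{1/(4d)}$, so that $t\le\ell/4$. For the two tori, the numbers of points in $B_{3\ell}$ are binomial with the same mean. So the two samples can be coupled to agree in $B_{3\ell}$ with probability $1-O(n^{-1/2})$. By Proposition~\ref{prop:flat}, w.o.p.\ both have rays shorter than $\ell^{\gamma/2}$, and both satisfy the oscillation bound of Lemma~\ref{lem:compare} with $\theta\lesssim\ell^{-\gamma}$. On these events $\fint_{B_{\ell/2}}|\nabla u|\lesssim\ell^{-\gamma/4}$. Since $u$ is $2$-Lipschitz, Poincar\'e's inequality gives
\[
t^{-1}\osc_{B(x,t)}u\lesssim\Big(\fint_{B(x,t)}|\nabla u|\Big)^{1/(d+1)} .
\]
Average over $x\in B_{\ell/4}$ and use the translation invariance of each sample. We find $|f(n)-f(n')|\lesssim n^{-c}$, with $c>0$ depending only on $d$.

Summing along $n_0,n_0^2,n_0^4,\dots$ with $n_0=\lfloor t^{A'}\rfloor$ gives $f(n)\lesssim t^{-A}+t^{-cA'}$ for all $n$. Choose $A'\ge A/c$.
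\end{proof}

\begin{proposition}\label{prop:limit}
As $n\to\infty$, the pair $(\nu,\psi-\psi(0))$ converges locally in law to a pair $(\omega,\psi_\omega)$, where $\omega$ is a Poisson process of unit intensity. The limit is a solution, with map $T_\omega$, and obeys the bound of Theorem~\ref{thm:rays}. Moreover $\psi_\omega$ is a function of $\omega$. Up to additive constants it is equivariant under translations and under the symmetries of the cube.
\end{proposition}

\begin{proof}
The pairs are tight. By Theorem~\ref{thm:rays}, the size of the cells meeting a fixed ball is tight too. Since ties in the maximum defining $T$ form a null set, the volumes of the cells pass to the limit. So every limit point is a stationary solution with the same tail bound.

Couple two limit points so that they are conditionally independent given $\omega$. The coupling is stationary. In Lemma~\ref{lem:compare} let $\ell\to\infty$. Then $\theta\to0$ in probability, while the average of $|Tx-T'x|$ has bounded expectation. Hence $\E|\nabla u(0)|=0$ and the two potentials coincide. This shows that the limit is unique and is a function of $\omega$. Equivariance is inherited from the torus.
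\end{proof}

\section{The linear response approach}\label{sec:response}

In this section $\nu'$ is the sample $X_1',X_2,\dots,X_n$, and $\nu$ is obtained by replacing $X_1'$ by an independent point $X_1$. We call $X_1$, $X_1'$ and their periodic copies the \emph{sources}. After a translation we may take $X_1=0$, and $\nu'$ is still a uniform sample.

Far from the sources, the response $u=\psi-\psi'$ varies very little. It therefore moves only thin layers of mass across the faces of the cells, and it solves a linear network equation. Averaging this equation shows that the flux $T-T'$ equals $\kappa\nabla u$ at large scales. This identifies $u$, and the Efron--Stein inequality then identifies $F$.

\subsection{Preliminaries}

Fix a constant $z_0\ge2$ that is at least $16$ times the bound on $\|u\|_\infty$ in Proposition~\ref{prop:green}. Define
\[
Z(x)=\inf\Big\{z\ge z_0:\ \osc_{B(x,t)}\psi'\le t/8\ \text{ for all }t\ge z\Big\}.
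\]
By Theorem~\ref{thm:rays}, $Z(x)$ has moments of all orders, uniformly in $n$ and $x$. By Proposition~\ref{prop:flat}, $\sup Z\le L^\eps$ w.o.p.\ for every $\eps>0$.

For $t\ge Z(x)$ both potentials oscillate by at most $t/4$ in $B(x,t)$. So a segment that meets $B(x,t)$, and on which one of them has slope one, has length at most $t/3$. Consequently every cell that meets $B(x,t)$, or has its centre in $B(x,4t/3)$, lies in $B(x,2t)$. There are $O(t^d)$ such cells. We define $Z$ in the same way for $\psi_\omega$.

For distinct points $x,y,y'$ set
\[
\alpha_{yy'}(x)=\Big|\frac{y-x}{|y-x|}-\frac{y'-x}{|y'-x|}\Big| .
\]
With $a=|x-y|$, $b=|x-y'|$ and $D=|y-y'|$, the law of cosines reads
\begin{equation}\label{eq:cos}
D^2-(a-b)^2=ab\,\alpha_{yy'}(x)^2 .
\end{equation}

\begin{lemma}\label{lem:slack}
Let $R\ge1$. If the cell of $y'$ in a solution lies in $B(y',R)$ and $0<|y-y'|\le R$, then $\psi(y)-\psi(y')\le(1-cR^{-3})|y-y'|$, where $c=c(d)>0$.
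\end{lemma}

\begin{proof}
The cell has unit volume. It therefore contains a point $x$ whose distance $\varrho$ from the line through $y$ and $y'$ satisfies $\varrho^{d-1}R\gtrsim1$, so that $\varrho^2\gtrsim1/R$. Computing the area of the triangle $xyy'$ in two ways gives $D\varrho\le ab\,\alpha_{yy'}(x)$. By \eqref{eq:cos},
\[
D^2-(a-b)^2\ge\frac{D^2\varrho^2}{ab}\gtrsim D^2R^{-3}.
\]
Finally $\psi(y)-\psi(y')\le a-b$, because $Tx=y'$.
\end{proof}

Let $z\in B(x,1)$, and suppose that $y=Tz$ and $y'=T'z$ are distinct and are not sources. Then
\[
|z-y|-|z-y'|\le\psi(y)-\psi(y'),\qquad|z-y'|-|z-y|\le\psi'(y')-\psi'(y).
\]
Also $|\nabla u(z)|=\alpha_{yy'}(z)$ for a.e.\ such $z$. Lemma~\ref{lem:slack} and \eqref{eq:cos} thus give
\begin{equation}\label{eq:dom}
|Tz-T'z|\lesssim Z(x)^3|\nabla u(z)| .
\end{equation}

We now define the limiting network. For distinct $y,y'\in\omega$, let $\Gamma_{yy'}$ be the set of $x$ at which both $y$ and $y'$ maximize $\psi_\omega(\cdot)-|x-\cdot|$. For a function $\beta$ put
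\[
c^\beta_{yy'}=\int_{\Gamma_{yy'}}\frac{\beta}{\alpha_{yy'}}\,d\mathcal H^{d-1},\qquad c_{yy'}=c^1_{yy'} .
\]
The argument for \eqref{eq:dom} shows that $|y-y'|\lesssim Z(0)^3\alpha_{yy'}$ on $\Gamma_{yy'}\cap B_1$. This set lies on the boundary of a convex set, so its area is bounded. Only $O(Z(0)^{2d})$ pairs contribute. Hence, for bounded $\beta\ge0$ supported in $B_1$,
\begin{equation}\label{eq:finite}
\E\sum_{\{y,y'\}}c^\beta_{yy'}|y-y'|^2\lesssim\E Z(0)^{2d+4}<\infty .
\end{equation}
From now on $\beta\ge0$ is smooth, supported in $B_1$, with $\int\beta=1$.

Consider random functions $\chi:\omega\to\R$, modulo constants, that are jointly stationary with $\omega$. Write $d\chi=\chi(y)-\chi(y')$ and
\[
\cE(\chi,\tilde\chi)=\E\sum_{\{y,y'\}}c^\beta_{yy'}\,d\chi\,d\tilde\chi
=\frac12\,\E\sum_{y\in\omega\cap[0,1)^d}\ \sum_{y'}c_{yy'}\,d\chi\,d\tilde\chi .
\]
The two expressions agree by stationarity. We call $\chi$ \emph{admissible} if
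\[
\cE(\chi,\chi)<\infty,\qquad\sup_{|z|\le1}\E|\chi(T_\omega z)-\chi(T_\omega0)|<\infty,\qquad\sum_{y'}c_{yy'}\,d\chi=0\quad(y\in\omega).
\]
Its \emph{slope} $s\in\R^d$ is defined by $\E[\chi(T_\omega z)-\chi(T_\omega0)]=s\cdot z$; the left side is additive in $z$ and locally bounded, hence linear. Its \emph{flux} $j\in\R^d$ is defined by $j\cdot e=\cE(\chi,\,y\mapsto e\cdot y)$, which is finite by \eqref{eq:finite}. Lemma~\ref{lem:cell} in the Appendix provides a constant $\kappa\in[0,\infty)$ such that
\begin{equation}\label{eq:ohm}
j=\kappa s\qquad\text{for every admissible }\chi .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $\delta>0$ and $K\ge1$. Let $r=r_n$ satisfy $L^\delta\le r\le L$, and let $x$ be uniform in $B_{Kr}$ and independent of everything else. At distance $r$ from a source we expect $u\approx r^{2-d}$ and $\nabla u\approx r^{1-d}$. Accordingly we set
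\[
\Theta(x)=r^{d-1}\int_{B(x,1)}|\nabla u|,\qquad\Xi(x)=r^{d-1}\int_{B(x,1)}|Tz-T'z|\,dz .
\]

\begin{lemma}\label{lem:moments}
The following hold, with constants depending only on $d$ and $K$ unless indicated.
\begin{enumerate}
\item[(a)] $\P(\sup_{B(x,1)}|u|>\lambda r^{2-d})\lesssim\lambda^{-1}$ for $\lambda\ge1$.
\item[(b)] $\E\,\Theta(x+z)^{5/4}\lesssim1$, uniformly in $z\in\R^d$.
\item[(c)] $\Xi(x)$ is at most the sum of a variable bounded in $L^{6/5}(\P)$ and a variable tending to $0$ in $L^1(\P)$.
\item[(d)] For fixed $\varrho\ge0$ let $t=2Z(x)+\varrho$. Outside an event whose probability tends to $0$, the variable $r^{d-1}\osc_{B(x,t)}u$ has expectation at most $C(\varrho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The law of $x+z$ on $\T_L$ has density at most $Cr^{-d}$. This is all we use, so take $z=0$. Let $t=\lambda r^{2-d}$, $z_1\ge z_0$, and
\[
\mathcal A=\{Z(x)\le z_1,\ |u|\le t\text{ in }B(x,2z_1)\}.
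\]
If $Z(x)\le z_1$ and $\mathcal A$ fails, then by \eqref{eq:mono} the ball $B(x,3z_1)$ contains a point of $\nu\cup\nu'$ at which $|u|>t$. By \eqref{eq:mono} and Proposition~\ref{prop:green}, $\T_L$ contains at most $Ct^{-d/(d-2)}$ such points. Hence
\begin{equation}\label{eq:Ac}
\P(\mathcal A^c)\lesssim\P(Z(x)>z_1)+z_1^d\lambda^{-d/(d-2)} .
\end{equation}
The choice $z_1=z_0\lambda^{1/4}$ gives (a).

Let $g_t=\int_{-t}^t\one_{\cC_s}\,ds$, so that $\int_{\T_L}g_t\le2t$. On $\mathcal A$ we have $g=g_t$ in $B(x,2)$. Lemma~\ref{lem:basic}(i), optimized in $h$, then gives $(\int_{B(x,1)}|\nabla u|)^2\lesssim z_1^d\int_{B(x,2)}g_t$. Thus $\E[\Theta(x)^2\one_{\mathcal A}]\lesssim z_1^d\lambda$. For $m\ge1$ take $\lambda=m^{(d-2)/(d-1)}$ and $z_1=z_0m^{0.01}$. With \eqref{eq:Ac} we get
\[
\P(\Theta(x)>m)\lesssim m^{0.04-d/(d-1)}\le m^{-1.29},
\]
which proves (b).

For (c), \eqref{eq:dom} bounds $\Xi(x)$ by $CZ(x)^3\Theta(x)$ plus the contribution of the cells of the sources. The first term is bounded in $L^{6/5}$ by (b) and H\"older's inequality. The two cells of the sources have total volume $2$ in $\T_L$, so the second term has expectation $O(r^{-1}L^{\delta/2})$.

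For (d), suppose that $B(x,2t)$ contains no source, which has probability tending to one. For $z\in B(x,t)$, \eqref{eq:mono} shows that $u(z)\le u(Tz)$, and that $u(Tz)$ is at most the average of $u$ over the $T'$-cell of $Tz$. This cell lies in $B(x,2t)$. The symmetric lower bound and Poincar\'e's inequality give
\[
\osc_{B(x,t)}u\lesssim t\int_{B(x,2t)}|\nabla u| .
\]
Cover $B(x,2t)$ by unit balls, and use (b), H\"older's inequality and the moments of $Z(x)$.
\end{proof}

The next proposition is the constitutive law.

\begin{proposition}\label{prop:ohm}
For every $f\in C_c^\infty(\R^d;\R^d)$,
\[
\mathcal D:=\frac1r\int f(z/r)\cdot\big(Tz-T'z-\kappa\nabla u(z)\big)\,dz\longrightarrow0\quad\text{in }L^1(\P).
\]
\end{proposition}

\begin{proof}
It suffices to treat $f=f_0e$ with a scalar function $f_0$ and a unit vector $e$. Choose $K$ with $\supp f_0\subset B_{K-1}$, and put
\[
I(x)=r^{d-1}\int\beta(z)\,e\cdot(T-T'-\kappa\nabla u)(x+z)\,dz .
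\]
By Lemma~\ref{lem:moments}, $I(x)$ is uniformly integrable. Replacing $f_0(\cdot/r)$ by its convolution with $\beta$ changes $\mathcal D$ by $O(1/r)$ in $L^1$. Therefore
\[
\E|\mathcal D|=|B_K|\,\E\big[\operatorname{sign}(\mathcal D)f_0(x/r)I(x)\big]+o(1).
\]
Let $S:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For $\lambda\ge1$ set
\[
Y(x)=\operatorname{sign}(\mathcal D)\,f_0(x/r)\,S\big(r^{d-2}u(x)/\lambda\big).
\]
By Lemma~\ref{lem:moments}(a) and uniform integrability, it is enough to prove that $\E[Y(x)I(x)]\to0$ for each fixed $\lambda$.

\emph{Step 1: the local limit.} View the configuration from $x$. Consider the points $\nu'-x$, the potential $\psi'(x+\cdot)-\psi'(x)$, the numbers $Z(x)$ and $Y(x)$, and the marks
\[
v_n(y)=r^{d-1}\big(u(x+y)-u(x)\big),\qquad y\in\nu'-x .
\]
By Lemma~\ref{lem:moments}(d) these are tight. Pass to a subsequence, and use Skorokhod's theorem to assume almost sure local convergence. By Proposition~\ref{prop:limit} the points and the potential converge to $(\omega,\psi_\omega)$. The potential $\psi(x+\cdot)-\psi(x)$ has the same limit, and the sources leave every bounded set.

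Call the limits of the marks and of $Y(x)$ respectively $v$ and $Y$, and put $\chi=Yv$. For fixed $z$, the laws of $x$ and $x+z$ merge in total variation, and $Y(x+z)-Y(x)\to0$ in probability. Hence $\chi$, modulo constants, is jointly stationary with $\omega$.

\emph{Step 2: linearization.} On a bounded set, $T$ and $T'$ are determined by a bounded number of points and by the values of $\psi$ and $\psi'$ there. By Lemma~\ref{lem:slack}, $|\psi_\omega(y)-\psi_\omega(y')|<|y-y'|$ for distinct $y,y'\in\omega$. So Lemma~\ref{lem:laguerre} applies along the segment joining the two vectors of values. Write $T,T'$ in coordinates centred at $x$. For every continuous $\eta$ of compact support, and all marks $\zeta_n\to\zeta$, we obtain
\begin{equation}\label{eq:lin}
r^{d-1}\int\eta\,(\zeta_n\circ T-\zeta_n\circ T')\longrightarrow\sum_{\{y,y'\}}c^\eta_{yy'}\,dv\,d\zeta .
\end{equation}

\emph{Step 3: $\chi$ is admissible.} Take $\zeta_n$ to be the indicator of one point, and $\eta=1$ on a large ball. The left side of \eqref{eq:lin} vanishes, because both cells of that point have unit volume. Thus $v$, and hence $\chi$, is harmonic.

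Next take $\zeta_n=v_n$ and $\eta=\beta$. The left side becomes $r^{2d-2}\int\beta(z)g(x+z)\,dz$. On $\{Y\ne0\}$ we eventually have $g=g_t$ in $B(x,1)$, with $t=3\lambda r^{2-d}$. Since $\int_{\T_L}g_t\le2t$, Fatou's lemma gives $\cE(\chi,\chi)\lesssim\lambda\|f_0\|_\infty^2$. The bound on the increments of $\chi$ follows from Lemma~\ref{lem:moments}(d) and Fatou's lemma.

\emph{Step 4: conclusion.} Take $\zeta_n(y)=e\cdot y$ and $\eta=\beta$ in \eqref{eq:lin}. By uniform integrability, the part of $\E[Y(x)I(x)]$ that comes from $T-T'$ converges to $j\cdot e$.

For a.e.\ $z$, both maps eventually send $z$ to the same point, which converges to $T_\omega z$. By \eqref{eq:mono}, $r^{d-1}(u(x+z)-u(x))\to v(T_\omega z)$, and this convergence is locally bounded. Integrating by parts,
\[
\E\Big[Y(x)\,r^{d-1}\int\beta(z)\nabla u(x+z)\,dz\Big]\longrightarrow-\E\int\nabla\beta(z)\,\chi(T_\omega z)\,dz=s .
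\]
Hence $\E[Y(x)I(x)]\to e\cdot(j-\kappa s)$, which is zero by \eqref{eq:ohm}.
\end{proof}

\begin{proposition}\label{prop:response}
We have $\kappa>0$. The error $\mathsf e=u-\kappa^{-1}\big(G(\cdot-X_1)-G(\cdot-X_1')\big)$ satisfies $\E\|\mathsf e\|_2^2=o(\|G\|_2^2)$.
\end{proposition}

\begin{proof}
Let $\hat u=r^{d-2}u(r\,\cdot)$. By Proposition~\ref{prop:green} and Lemma~\ref{lem:moments}(b), $\hat u$ is bounded in probability in $BV_{\rm loc}$, hence tight in $L^1_{\rm loc}$. For $w\in C_c^\infty(\R^d)$,
\[
\int w(z/r)\,d(\nu-\nu')=\int\big(w(Tz/r)-w(T'z/r)\big)\,dz .
\]
Replacing the integrand on the right by $r^{-1}\nabla w(z/r)\cdot(Tz-T'z)$ produces an error at most $Cr^{-2}\sup Z\int_{B_{Kr}}|Tz-T'z|\,dz$ w.o.p., for a suitable $K$. This tends to zero in probability by Lemma~\ref{lem:moments}(c). Proposition~\ref{prop:ohm} now gives
\begin{equation}\label{eq:poisson}
\int w(z/r)\,d(\nu-\nu')+\kappa\int\hat u\,\Delta w\longrightarrow0\quad\text{in probability}.
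\end{equation}
The first term does not tend to zero for every $w$, so $\kappa\neq0$.

\emph{Dimension three.} Take $r=L$. Every limit point $(U,b)$ of $(\hat u,X_1'/L)$ satisfies $-\kappa\Delta U=\delta_0-\delta_b$ on $\T^3$ and $\int U=0$. Also $LG(L\,\cdot)$ converges in $L^2(\T^3)$ to the Green function of $\T^3$. So $L\,\mathsf e(L\,\cdot)\to0$ in $L^1(\T^3)$ in probability. By Proposition~\ref{prop:green} it is bounded in weak $L^3$ by a deterministic constant. It therefore tends to zero in $L^2(\T^3\times\P)$, that is, $\E\|\mathsf e\|_2^2=o(L)$.

\emph{Dimension four.} Let $L^\delta\le r\le L^{1-\delta}$ and $t=r^{-2}$. Then $|X_1'|/r\to\infty$ in probability. Every limit point $U$ of $\hat u$ belongs to weak $L^2(\R^4)$ and solves $-\kappa\Delta U=\delta_0$. A harmonic function in weak $L^2$ vanishes, so $U=(4\pi^2\kappa|z|^2)^{-1}$. The same holds for $-u$ around $X_1'$. Thus, for every fixed $J$,
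\begin{equation}\label{eq:near}
r^{-4}\,\E\big|\{|\mathsf e|>2t\}\cap\big(B(X_1,Jr)\cup B(X_1',Jr)\big)\big|\longrightarrow0 .
\end{equation}

We claim that little of $\{u>t\}$ lies farther away:
\begin{equation}\label{eq:far}
\lim_{J\to\infty}\limsup_{n\to\infty}\ r^{-4}\,\E\big|\{u>t\}\setminus B_{4Jr}\big|=0 .
\end{equation}
All sets here are subsets of $\T_L$. The quantity under the expectation is $O(r^4)$, so we may assume that all rays are shorter than $r$. Put $R=Jr$. Use \eqref{eq:flux} with $w=0$ on $B_R$ and $w=1$ outside $B_{2R}$. Its first term on the right is nonpositive, since $w(X_1)=0$. So for all levels $t'\ge t/4$,
\[
|\cC_{t'}\setminus B_{3R}|\le k:=\frac CR\int_{\{u>t/4\}\cap B_{3R}}|Tz-T'z|\,dz .
\]
Apply Lemma~\ref{lem:moments}(a) and (c) at scale $R$, with $K=4$ and $\lambda=J^2/4$. H\"older's inequality gives $\limsup_n\E k\lesssim J^{-1/3}$.

Let $\zeta$ equal $0$ on $B_{3R}$ and $1$ outside $B_{4R}$. Let $\phi$ equal $1$ on $[t/2,t]$ and $0$ outside $(t/4,2t)$. Proposition~\ref{prop:green} gives $M\lesssim r^4$ and $\int|\nabla(\zeta\phi(u))|\lesssim r^3$. Lemma~\ref{lem:basic}(ii) with $h=\eps r^{-3}$, $\eps\le1$, yields
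\[
\int\zeta\phi(u)|\nabla u|\lesssim r(k/\eps+\eps).
\]
Now apply the Sobolev inequality to $\zeta\min((u-t/2)_+,t/2)$, whose support has volume $O(r^4)$. We get
\[
\big(r^{-4}|\{u>t\}\setminus B_{4R}|\big)^{3/4}\lesssim k/\eps+\eps+1/J .
\]
Letting $n\to\infty$, then $J\to\infty$, then $\eps\to0$ proves \eqref{eq:far}. By symmetry the same holds for $\{u<-t\}$ around $X_1'$.

At distance more than $Jr$ from both sources, the Green function terms in $\mathsf e$ are $O(t/J^2)$. Combining \eqref{eq:near} and \eqref{eq:far}, we find $t^2\,\E|\{|\mathsf e|>2t\}|\to0$. The sequence $r_n$ was arbitrary, so this is uniform for $t\in[L^{-2+2\delta},L^{-2\delta}]$. For all $t$ we have $|\{|\mathsf e|>t\}|\lesssim\min(n,t^{-2})$, and $\|\mathsf e\|_\infty\lesssim1$. Therefore
\[
\E\|\mathsf e\|_2^2=\int_0^\infty2t\,\E|\{|\mathsf e|>t\}|\,dt\le C+C\delta\log L+o(\log L).
\]
Since $\delta$ is arbitrary, \eqref{eq:normG} concludes the proof.
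\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H=\psi-\kappa^{-1}G*\nu$. It has zero spatial mean and a translation invariant law, so $\E H=0$. Resampling $X_1$ changes $H$ by $\mathsf e$. The Efron--Stein inequality and Proposition~\ref{prop:response} give
\begin{equation}\label{eq:H}
\E\big\|\psi-\kappa^{-1}G*\nu\big\|_2^2=o\big(n\|G\|_2^2\big).
\end{equation}

Let $\mathcal U=\sum_{i<j}G(X_i-X_j)$, and let $F',\mathcal U'$ be the values of $F,\mathcal U$ for $\nu'$. By the optimality of $\psi$ and $\psi'$,
\[
\psi'(X_1)-\psi'(X_1')\le F-F'\le\psi(X_1)-\psi(X_1') .
\]
Let $\psi''$ and $H''$ correspond to a third sample, in which $X_1$ is replaced by another independent point. By Proposition~\ref{prop:green}, both $\psi$ and $\psi'$ are within $O(1)$ of $\psi''$. Since $G$ is bounded,
\[
(F-\mathcal U/\kappa)-(F'-\mathcal U'/\kappa)=H''(X_1)-H''(X_1')+O(1).
\]
Now $H''$ is independent of $X_1$ and $X_1'$. By \eqref{eq:H}, the right side has second moment $O(1)+o(\|G\|_2^2)=o(\|G\|_2^2)$. A second use of the Efron--Stein inequality gives
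\[
\Var(F-\mathcal U/\kappa)=o\big(n\|G\|_2^2\big),\qquad\text{whereas}\qquad\Var\mathcal U=\tfrac{n-1}2\|G\|_2^2 .
\]
It remains to find the limit law of the degenerate $U$-statistic $\mathcal U$.

Let $d=3$. Then $L^{-2}\mathcal U=n^{-1}\sum_{i<j}LG(X_i-X_j)$. The kernel $LG(L\,\cdot)$ converges in $L^2(\T^3)$ to the Green function of $\T^3$, whose eigenvalues are $(4\pi^2|k|^2)^{-1}$ for $k\ne0$. Replacing the kernel by its limit changes $L^{-2}\mathcal U$ by $o(1)$ in $L^2(\P)$. Theorem~\ref{thm:quoted}(b) gives the limit $(8\pi^2)^{-1}\sum_{k\neq0}|k|^{-2}(N_k^2-1)$. Finally $n^{2/3}W_1=L^{-2}F$.

Let $d=4$, and apply Theorem~\ref{thm:quoted}(c) to $h_n(x,y)=G(x-y)$. We have $\E h_n^2\asymp(\log n)/n$ and $\E h_n^4\lesssim1/n$. The eigenvalues of $h_n$ are at most $CL^2/(n|k|^2)$. The sum of their fourth powers is $\E\bar h_n^2$, which is therefore $O(n^{-2})$. The ratio in Theorem~\ref{thm:quoted}(c) is $O((\log n)^{-2})$, so $\mathcal U$ is asymptotically normal. By \eqref{eq:normG}, $\Var\mathcal U\sim n\log n/(64\pi^2)$. Finally $n^{3/4}W_1=n^{-1/2}F$.
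\end{proof}

\appendix
\section{Auxiliary results}\label{sec:app}

The first lemma is the formula for the Hessian of semi-discrete transport~\cite{KMT}. We include a proof because our cost is singular.

\begin{lemma}\label{lem:laguerre}
Let $y_1,\dots,y_N$ be distinct points and $t_1,\dots,t_N$ real numbers with $|t_i-t_j|<|y_i-y_j|$ for $i\ne j$. Let $T_{\mathbf t}x$ be the point $y_i$ that maximizes $t_i-|x-y_i|$, and let $\Gamma_{ij}$ be the set where both $i$ and $j$ are maximizers. For $\eta\in C_c(\R^d)$ and $\zeta:\{y_i\}\to\R$, the map $\mathbf t\mapsto\int\eta\,\zeta\circ T_{\mathbf t}$ is $C^1$. Its derivative in the direction $v\in\R^N$ is
\[
\sum_{i<j}(v_i-v_j)\big(\zeta(y_i)-\zeta(y_j)\big)\int_{\Gamma_{ij}}\frac{\eta}{\alpha_{y_iy_j}}\,d\mathcal H^{d-1},
\]
and these integrals are jointly continuous in $\mathbf t$ and in the points.
\end{lemma}

\begin{proof}
The cell of $y_i$ is $\bigcap_{j\ne i}\{f_{ij}\ge t_j-t_i\}$, where $f_{ij}(x)=|x-y_j|-|x-y_i|$. By the strict inequality and \eqref{eq:cos}, $f_{ij}$ is smooth near its level set $\{f_{ij}=t_j-t_i\}$, and $|\nabla f_{ij}|=\alpha_{y_iy_j}>0$ there.

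At a point where three indices tie, the three corresponding unit vectors are thus pairwise distinct. Three distinct points of a sphere are not collinear, so two such level sets meet transversally. In particular their intersection is $\mathcal H^{d-1}$-null. By the implicit function theorem and dominated convergence, the surface integrals are continuous in all parameters.

For $j\ne i$, the coarea formula shows that the derivative in $t_j$ of the $\eta$-measure of the cell of $y_i$ is $-\int_{\Gamma_{ij}}\eta/\alpha_{y_iy_j}$. The derivative in $t_i$ follows, since adding a constant to $\mathbf t$ changes nothing.
\end{proof}

\begin{lemma}\label{lem:cell}
There is $\kappa\in[0,\infty)$ such that $j=\kappa s$ for every admissible $\chi$.
\end{lemma}

\begin{proof}
Replacing the increments of $\chi$ by their conditional expectations given $\omega$ preserves admissibility, slope and flux. So we may assume that $\chi$ is a function of $\omega$. Such admissible functions form a vector space. We first show that
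\begin{equation}\label{eq:energy}
\cE(\chi,\chi)=s\cdot j .
\end{equation}

Put $\tilde\chi(y)=\chi(y)-\chi(T_\omega0)-s\cdot y$. It has finite energy by \eqref{eq:finite}. The Poisson process is ergodic under each nonzero translation, so the mean ergodic theorem gives $R^{-1}\E|\tilde\chi(T_\omega(Rz))|\to0$ for every $z$. By dominated convergence,
\[
\E\int_{B_{2R}}|\tilde\chi\circ T_\omega|=o(R^{d+1}).
\]
With probability tending to one, all cells with centre in $B_R$ lie in $B_{2R}$. So for fixed $\eps>0$, only $o(R^d)$ points $y\in\omega\cap B_R$ satisfy $|\tilde\chi(y)|>\eps R/2$, in probability.

Let $\tau$ be $\tilde\chi$ truncated at $\pm\eps R$. Test the harmonicity of $\chi$ against $\beta(y/R)\tau(y)$:
\[
\sum_{y,y'}\beta(y/R)\,c_{yy'}\,d\chi\,d\tau=-\sum_{y,y'}c_{yy'}\,d\chi\;\tau(y')\big(\beta(y/R)-\beta(y'/R)\big).
\]
The right side is at most $C\eps\sum_{y\in B_R}\sum_{y'}c_{yy'}|d\chi||y-y'|$ in absolute value, which has expectation $O(\eps R^d)$.

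On the left, $|d\tau|\le|d\tilde\chi|$, and $d\tau=d\tilde\chi$ unless $|\tilde\chi(y)|>\eps R/2$ or $|d\tilde\chi|>\eps R/2$. The stationary weights $\sum_{y'}c_{yy'}|d\chi||d\tilde\chi|$ are integrable, so these exceptional terms contribute $o(R^d)$ in probability. By the ergodic theorem the left side is $R^d(2\cE(\chi,\tilde\chi)+o(1))$. As $\eps$ is arbitrary, $\cE(\chi,\tilde\chi)=0$. This is \eqref{eq:energy}.

If $s=0$, then $\cE(\chi,\chi)=0$ and hence $j=0$. Thus $j$ is a linear function of $s$ on the subspace of attainable slopes. By Proposition~\ref{prop:limit}, this subspace and this linear map are invariant under the symmetries of the cube. So the subspace is $\{0\}$ or $\R^d$, and the map is a scalar $\kappa$. By \eqref{eq:energy} we may take $\kappa\ge0$.
\end{proof}

We have used the Efron--Stein and McDiarmid inequalities as stated in~\cite{BLM}, the former also for $L^2$-valued functions, by summing over an orthonormal basis. The other probabilistic results we quoted are the following.

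\begin{theorem}\label{thm:quoted}\leavevmode
\begin{enumerate}
\item[(a)] {\rm(\cite{SY}; \cite[Theorem 1.1]{GTS}.)} Let $d\ge3$ and $A>1$. Outside an event of probability $O(n^{-A})$, the uniform measure on $(0,1)^d$ can be coupled with the empirical measure of $n$ independent uniform points so that no mass moves farther than $C_A(\log n/n)^{1/d}$.
\item[(b)] {\rm(\cite[Section 5.5.2]{Ser}.)} Let $Y_i$ be i.i.d. Let $h$ be a symmetric square-integrable kernel with $\E h(y,Y_1)=0$ and with eigenvalues $\lambda_k$. Then $n^{-1}\sum_{i<j\le n}h(Y_i,Y_j)$ converges in law to $\frac12\sum_k\lambda_k(N_k^2-1)$.
\item[(c)] {\rm(\cite[Theorem 1]{Hall}.)} Let $h_n$ be kernels as in (b), and put $\bar h_n(x,y)=\E[h_n(Y_1,x)h_n(Y_1,y)]$. Suppose that, with all kernels evaluated at $(Y_1,Y_2)$,
\[
\frac{\E\bar h_n^2+n^{-1}\E h_n^4}{(\E h_n^2)^2}\longrightarrow0 .
\]
Then $\sum_{i<j\le n}h_n(Y_i,Y_j)$ is asymptotically normal with mean zero and variance $\frac12n^2\E h_n^2$.
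\end{enumerate}
\end{theorem}

\end{document}
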